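\documentclass[11pt]{amsart}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathcal{Q}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{Tr}


\begin{document}

\title[Asymptotically sharp eigenvalue estimates]{Asymptotically sharp eigenvalue estimates for magnetic Schr\"odinger operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Eigenvalues and eigenvalue sums of magnetic Schr\"odinger operators with non-negative potentials are bounded in terms of the lowest eigenvalue alone. The leading constants are those of the ball and are therefore optimal. The bounds are new also for the Dirichlet Laplacian.
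\end{abstract}

\maketitle

\section{Introduction and main results}

This paper is concerned with how large the $k$-th eigenvalue of a magnetic Schr\"odinger operator can be when the first one is given. Let $\Omega\subset\R^d$, $d\geq2$, be open, let $0\leq V\in L_{1,loc}(\Omega)$ and $A\in L_{2,loc}(\Omega,\R^d)$, and let $H$ be the operator in $L_2(\Omega)$ associated with the closure of the form
\[
h[u]:=\int_\Omega\left(|\nabla_Au|^2+V|u|^2\right)dx,\qquad \nabla_A:=\nabla-iA,\quad u\in C_0^\infty(\Omega).
\]
Throughout, $H$ is supposed to have discrete spectrum $0<\lambda_1\leq\lambda_2\leq\ldots$. Frank, Laptev and Molchanov \cite{FLM} proved that
\begin{align}
\sum_j(\lambda-\lambda_j)_+&\geq\frac2{d+2}H_d^{-1}\lambda_1^{-d/2}(\lambda-\lambda_1)_+^{1+d/2},\label{eq:flm1}\\
\sum_{j=1}^k(\lambda_j-\lambda_1)&\leq\frac d{d+2}H_d^{2/d}\lambda_1k^{1+2/d},\label{eq:flm2}
\end{align}
extending results of Laptev \cite{L} and Hermi \cite{H} on the Dirichlet Laplacian. To describe the constant, write $j_\nu$ for the first positive zero of the Bessel function $J_\nu$ and put
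\[
R:=j_{(d-2)/2},\qquad z(r):=\Gamma(d/2)\,(2/r)^{(d-2)/2}J_{(d-2)/2}(r).
\]
The ball $B:=\{|x|<R\}$ has lowest Dirichlet eigenvalue $1$ with eigenfunction $z(|x|)$, and $z(0)=1$. If $v_d$ is the volume of the unit ball, then
\[
H_d=\frac{(2\pi)^d}{v_d\int_Bz(|x|)^2\,dx}.
\]

Bounds of the same order in $k$ have also been derived from Yang's inequality, by Cheng and Yang \cite{CY}, by Harrell and Hermi \cite{HH} and, in an abstract setting, by Harrell and Stubbe \cite{HS}. For the Laplacian in the plane, the best such estimates that we know of are
\begin{equation}\label{eq:known}
\lambda_{k+1}\leq\frac{\sqrt{41}}3\,k\lambda_1\quad(k\geq3),\qquad
\frac1k\sum_{j=1}^k\lambda_j\leq\frac78\,k\lambda_1\quad(k\geq4),
\end{equation}
from \cite{CY} and \cite{HH}, respectively. There are sharp inequalities for low and for consecutive eigenvalues \cite{AB,LTZ,HSZZ}, but they do not give the correct growth in $k$. On the other hand, for a \emph{fixed} domain Weyl's law and the Faber--Krahn inequality give $\lim_{k\to\infty}k^{-2/d}\lambda_k/\lambda_1\leq K_d^{2/d}$, with equality for balls, where
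\[
K_d:=\frac{(2\pi)^d}{v_d|B|}.
\]
Harrell and Hermi \cite{HH} single this out as the ideal constant for a universal bound. It is much smaller than the known ones: $K_2\approx0.692$ and $K_3\approx0.456$, while $H_2\approx2.566$ and $H_3=3$. Since Weyl's law is not uniform in the domain, it yields no universal bound by itself.

We shall show that universal bounds with the constant $K_d$ do hold, for sums as well as for individual eigenvalues, and for all $\Omega$, $A$ and $V$ as above. For $0\leq r<R$ let
\begin{gather*}
M(r):=\int_B\min\Big\{1,\frac{z(|x|)}{z(r)}\Big\}^2dx,\qquad H_d(r):=\frac{(2\pi)^d}{v_dM(r)},\\
\tau(r):=\frac1{M(r)}\int_B\Big(\frac{z(|x|)}{z(r)}-1\Big)_+dx .
\end{gather*}
As $r$ runs from $0$ to $R$, the number $H_d(r)$ decreases from $H_d$ to $K_d$. Our result on sums reads as follows.

\begin{theorem}\label{sums}
For all $0\leq r<R$, $\lambda>\lambda_1$ and $k\in\N$,
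\begin{align}
\sum_j(\lambda-\lambda_j)_+&\geq\frac2{d+2}H_d(r)^{-1}\lambda_1^{-d/2}\big(\lambda-(1+\tau(r))\lambda_1\big)_+^{1+d/2},\label{eq:family1}\\
\sum_{j=1}^k(\lambda_j-\lambda_1)&\leq\Big(\frac d{d+2}H_d(r)^{2/d}k^{1+2/d}+\tau(r)k\Big)\lambda_1.\label{eq:family2}
\end{align}
In particular, with $b_d:=R/\sqrt{d(d+2)}$,
\begin{align}
\sum_j(\lambda-\lambda_j)_+&\geq\frac2{d+2}\,\frac{(\lambda-\lambda_1)^{1+d/2}}{K_d\,\lambda_1^{d/2}}\bigg(1-b_d\sqrt{\frac{\lambda_1}{\lambda-\lambda_1}}\bigg)_+^{d+1},\label{eq:explicit1}\\
\sum_{j=1}^k(\lambda_j-\lambda_1)&\leq\Big(\frac d{d+2}K_d^{2/d}k^{1+2/d}+\frac{4\pi}{(d+2)v_d^{2/d}}\,k^{1+1/d}\Big)\lambda_1.\label{eq:explicit2}
\end{align}
\end{theorem}

The choice $r=0$ gives \eqref{eq:flm1} and \eqref{eq:flm2}. This choice is never the best one, since $M(r)=M(0)(1+r^2/d+O(r^4))$ and $\tau(r)=O(r^{d+2})$ as $r\to0$. Hence Theorem \ref{sums} is strictly stronger than the theorem of \cite{FLM} for every $\lambda>\lambda_1$ and every $k$. In the plane, \eqref{eq:explicit2} becomes
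\[
\frac1k\sum_{j=1}^k\lambda_j\leq\Big(\frac2{j_0^2}\,k+\sqrt k+1\Big)\lambda_1,\qquad\frac2{j_0^2}\approx0.346,
\]
which improves on the second bound in \eqref{eq:known} for all $k\geq7$.

The usual ways of passing from sums to individual eigenvalues lose a constant factor. Our second theorem avoids this loss by a different argument. We write $N(\lambda):=\#\{j:\lambda_j<\lambda\}$. Here and below, $C$ and $c$ are positive constants depending only on $d$.

\begin{theorem}\label{single}
For all $\lambda\geq\lambda_1$ and $k\in\N$,
\begin{align}
N(\lambda)&\geq K_d^{-1}\Big(\frac\lambda{\lambda_1}\Big)^{d/2}-C\Big(\frac\lambda{\lambda_1}\Big)^{(d-1)/2}\log\frac{2\lambda}{\lambda_1},\label{eq:count}\\
\lambda_k&\leq\Big(K_d^{2/d}k^{2/d}+Ck^{1/d}\log(2k)\Big)\lambda_1.\label{eq:single}
\end{align}
\end{theorem}

For the Dirichlet Laplacian on $B$ the two-term Weyl law \cite{I,SV} gives $\lambda_k=(K_dk)^{2/d}+a_dk^{1/d}+o(k^{1/d})$ with $a_d>0$. Together with the two theorems this proves

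\begin{corollary}\label{sharp}
For all sufficiently large $k$,
\begin{gather*}
ck^{1/d}\leq\sup\frac1k\sum_{j=1}^k\frac{\lambda_j}{\lambda_1}-\frac d{d+2}(K_dk)^{2/d}\leq Ck^{1/d},\\
ck^{1/d}\leq\sup\frac{\lambda_k}{\lambda_1}-(K_dk)^{2/d}\leq Ck^{1/d}\log k,
\end{gather*}
where the suprema are taken over all $\Omega$, $A$ and $V$.
\end{corollary}

Thus the leading constants are optimal, and so is the order of the second term in \eqref{eq:explicit2}. We do not determine the best coefficient of that term, and we do not know whether the logarithm in \eqref{eq:single} can be removed. For the first few $k$, commutator bounds such as \eqref{eq:known} remain better than \eqref{eq:explicit2}.

For $k=2$ the supremum can be found exactly. This answers a question raised in \cite{FLM}.

\begin{theorem}\label{ppw}
One has $\lambda_2/\lambda_1\leq j_{d/2}^2/j_{(d-2)/2}^2$, with equality for the Dirichlet Laplacian on a ball.
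\end{theorem}

For $A\equiv0$ this is the theorem of Ashbaugh and Benguria \cite{AB}. Our only contribution to it is the observation that their argument uses nothing about the ground state but its modulus.

\section{Proof of the theorems}

\subsection{The ingredients}

We denote the form domain of $H$ by $\Q$ and the $L_2$-norm by $\|\cdot\|$, and we extend functions on $\Omega$ by zero. The proofs rest on four propositions, which are established in Sections \ref{sec:sums}--\ref{sec:ground}. The first two bound the spectrum in terms of a single trial function.

\begin{proposition}\label{riesz}
Let $0\neq\chi\in\Q$ with $|\chi|\leq1$. Then for all $\lambda>0$,
\[
\sum_j(\lambda-\lambda_j)_+\geq\frac2{d+2}\,\frac{v_d}{(2\pi)^d}\,\|\chi\|^2\Big(\lambda-\frac{h[\chi]}{\|\chi\|^2}\Big)_+^{1+d/2}.
\]
\end{proposition}

This is essentially known. When $\chi$ is a ground state it is in \cite{L,FLM}, and for the Laplacian and general $\chi$ it is due to Harrell, Provenzano and Stubbe \cite{HPS}. The counterpart for the counting function is our main new tool.

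\begin{proposition}\label{counting}
Let $\chi\in\Q$ with $|\chi|\leq1$. Then for all $\lambda>0$ and $0<\epsilon\leq1/2$,
\begin{align*}
\frac{(2\pi)^d}{v_d\lambda^{d/2}}N(\lambda)\geq{}&\int\big(2|\chi|^4-|\chi|^2\big)\,dx-C\epsilon\|\chi\|^2\\
&-C\log\frac1\epsilon\,\Big(\frac{h[\chi]}\lambda+\frac1{\sqrt\lambda}\int|\chi|\,|\nabla_A\chi|\,dx\Big).
\end{align*}
\end{proposition}

In \cite{HPS} asymptotically sharp bounds are obtained by building $\chi$ from the distance to the boundary, so that they depend on the geometry of $\Omega$. We instead truncate the modulus of a ground state and keep its phase. By scaling we \emph{assume from now on that $\lambda_1=1$}. Let $\omega$ be any eigenfunction for $\lambda_1$ and put
\[
\rho:=|\omega|,\qquad m(s):=|\{\rho>s\}|,\qquad\sigma:=|\nabla_A\omega|^2-|\nabla\rho|^2+V\rho^2.
\]
By the diamagnetic inequality \cite{LL}, $\rho\in H^1(\R^d)$ and $\sigma\geq0$.

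\begin{proposition}\label{trunc}
Let $F:[0,\infty)\to[0,\infty)$ be continuous and piecewise linear with finitely many pieces, and let $F(0)=0$. Then $\omega_F:=F(\rho)\omega/\rho$ belongs to $\Q$, and
\begin{gather}
|\nabla_A\omega_F|^2+V|\omega_F|^2=F'(\rho)^2|\nabla\rho|^2+\frac{F(\rho)^2}{\rho^2}\,\sigma,\label{eq:density}\\
\int\Big(F'(\rho)|\nabla\rho|^2+\frac{F(\rho)}\rho\,\sigma\Big)dx=\int\rho F(\rho)\,dx.\label{eq:identity}
\end{gather}
\end{proposition}

If $0\leq F'\leq1/s$, then also $F(\rho)/\rho\leq1/s$, and the two formulas give
\begin{equation}\label{eq:energy}
h[\omega_F]\leq\frac1s\int\rho F(\rho)\,dx.
\end{equation}
For $F(\rho)=\min\{1,\rho/s\}$ we write $\omega_s$ instead of $\omega_F$. In this case \eqref{eq:energy} says that
\begin{equation}\label{eq:energy2}
h[\omega_s]\leq\|\omega_s\|^2+\int(\rho/s-1)_+\,dx.
\end{equation}

Finally, let $\rho^*(|x|)$ be the symmetric decreasing rearrangement of $\rho$.

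\begin{proposition}\label{chiti}
The quotient $\rho^*/z$ is non-decreasing on $(0,R)$. In particular, $\rho^*(0)=\|\omega\|_\infty$ is finite and $\rho^*\geq\|\omega\|_\infty z$ on $[0,R)$.
\end{proposition}

This is a form of Chiti's comparison theorem \cite{Ch}. In the magnetic case the last inequality is in \cite{FLM}. We also need the monotonicity, which lets us match $\rho^*$ and $z$ at any radius.

\subsection{Proof of Theorem \ref{sums}}

Normalize $\omega$ by $\rho^*(r)=1$. By Proposition \ref{chiti} we have $1\leq\rho^*\leq z/z(r)$ on $[0,r]$ and $z/z(r)\leq\rho^*\leq1$ on $[r,R)$. Hence
\[
\|\omega_1\|^2=\int\min\{1,\rho\}^2\,dx\geq M(r),\qquad\int(\rho-1)_+\,dx\leq\tau(r)M(r).
\]
By \eqref{eq:energy2}, $h[\omega_1]\leq(1+\tau(r))\|\omega_1\|^2$, and Proposition \ref{riesz} with $\chi=\omega_1$ gives \eqref{eq:family1}. Consequently
\begin{align*}
\sum_{j=1}^k\lambda_j&=k\lambda_k-\sum_j(\lambda_k-\lambda_j)_+\\
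&\leq\sup_\lambda\Big(k\lambda-\frac2{d+2}H_d(r)^{-1}\big(\lambda-1-\tau(r)\big)_+^{1+d/2}\Big),
\end{align*}
and computing the supremum gives \eqref{eq:family2}.

To obtain the explicit bounds, let $R=R_1<R_2<\ldots$ be the positive zeros of $z$. We use the product formula $z(r)=\prod_n(1-r^2/R_n^2)$ and Rayleigh's sums $\sum R_n^{-2}=1/(2d)$ and $\sum R_n^{-4}=1/(2d^2(d+2))$; see \cite[Ch.~XV]{W}. Since $M(r)\geq v_dr^d$ and $\int_{|x|<r}z\,dx=-dv_dr^{d-1}z'(r)$, we have for $r>0$
\[
\tau(r)\leq-\frac{d\,z'(r)}{r z(r)}-1=2d\sum_n\frac{r^2}{R_n^4(1-r^2/R_n^2)}\leq b_d^2\,\frac{r^2}{R^2-r^2}.
\]
In terms of $y:=r^2/(R^2-r^2)$, which can be any positive number, we therefore have
\[
\tau(r)\leq b_d^2\,y,\qquad H_d(r)\leq K_d\,(R/r)^d=K_d\,(1+1/y)^{d/2}.
\]
Choosing $y=b_d^{-1}\sqrt{\lambda-1}$ in \eqref{eq:family1} and using $(1+1/y)^{-1}\geq(1-1/y)_+$, we obtain \eqref{eq:explicit1}. Choosing $y=b_d^{-1}\sqrt{d/(d+2)}\,(K_dk)^{1/d}$ in \eqref{eq:family2}, we obtain \eqref{eq:explicit2}. \qed

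\subsection{Proof of Theorem \ref{single}}

We shall apply Proposition \ref{counting} to a truncation of $\omega$. The error terms need not be small. We will see, however, that they are large only if a superlevel set of $\rho$ has larger volume than $B$, and that this excess volume outweighs them.

Normalize $\omega$ by $\|\omega\|_\infty=1$. Since $z(r)\geq c(R-r)$ on $[0,R]$, Proposition \ref{chiti} provides a constant $c_0=c_0(d)$ such that
\begin{equation}\label{eq:mlower}
m(a)\geq|B|-c_0a\qquad\text{for all }a>0.
\end{equation}
Put
\[
t:=L\lambda^{-1/2}\log\lambda,
\]
where $L\geq1$ will be fixed in Step 4 and depends only on $d$. Until then, constants do not depend on $L$. It suffices to prove \eqref{eq:count} for $\lambda$ above a threshold depending on $d$ and $L$. In particular, we assume $\lambda\geq4$ and $t\leq1$.

\emph{Step 1. An a priori bound.} The function $\chi=\omega_{4/\lambda}$ satisfies $\|\chi\|^2\geq m(4/\lambda)$. By \eqref{eq:energy2} and $\rho\leq1$,
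\[
h[\chi]\leq\|\chi\|^2+\frac\lambda4\,m(4/\lambda)\leq\frac\lambda2\|\chi\|^2.
\]
Proposition \ref{riesz} gives $\lambda N(\lambda)\geq\sum_j(\lambda-\lambda_j)_+\geq c\,m(4/\lambda)\lambda^{1+d/2}$. If $N(\lambda)\geq K_d^{-1}\lambda^{d/2}$, there is nothing to prove. So we may assume that
\begin{equation}\label{eq:mupper}
m(4/\lambda)\leq C.
\end{equation}

\emph{Step 2. Choice of the level.} Consider the non-increasing function
\[
\mu(a):=m(a)-|B|+(c_0+1)t.
\]
By \eqref{eq:mlower}, $\mu(t)\geq t$. By \eqref{eq:mupper}, there is $c_1=c_1(d)\geq1$ with $\mu(a)\leq c_1$ for $a\geq4/\lambda$. We take $\lambda$ so large that $t^2\geq8c_1/\lambda$.

Among the numbers $a=t,t/2,t/4,\ldots$ choose the smallest one satisfying both $a\geq4/\lambda$ and $a\mu(a)\geq t^2$. This is possible since $a=t$ qualifies. Call this number $2s$ and put $\delta:=\mu(2s)$. Then $2s\geq t^2/c_1\geq8/\lambda$. Thus $s\geq4/\lambda$, and minimality forces $s\mu(s)<t^2\leq2s\delta$. We have shown that
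\begin{equation}\label{eq:level}
2s\leq t\leq\delta,\qquad1/s\leq2\delta/t^2,\qquad\mu(s)\leq2\delta,\qquad m(s)\leq C.
\end{equation}
The third inequality and \eqref{eq:mlower} imply
\begin{equation}\label{eq:layers}
m(s)-m(2s)\leq\delta,\qquad m(s)-m(a)\leq2\delta+c_0a\quad\text{for all }a>0.
\end{equation}

\emph{Step 3. The trial function.} Now let $\chi:=\omega_F$ with $F(\rho)=\min\{1,(\rho/s-1)_+\}$. By \eqref{eq:energy} and \eqref{eq:level},
\begin{equation}\label{eq:chi1}
\|\chi\|^2\leq m(s)\leq C,\qquad h[\chi]\leq m(s)/s\leq C\delta/t^2.
\end{equation}
Since $2|\chi|^4-|\chi|^2\geq-1/8$, the first inequality in \eqref{eq:layers} gives
\begin{equation}\label{eq:chi2}
\int\big(2|\chi|^4-|\chi|^2\big)\,dx\geq m(2s)-\frac\delta8=|B|+\frac78\,\delta-(c_0+1)t.
\end{equation}
We claim that
\begin{equation}\label{eq:chi3}
\int|\chi|\,|\nabla_A\chi|\,dx\leq C\delta/t.
\end{equation}
The set $\{s<\rho\leq2t\}$ has measure at most $C\delta$ by \eqref{eq:layers}. Its contribution is therefore at most $(C\delta\,h[\chi])^{1/2}\leq C\delta/t$. On $\{\rho>2t\}$ we have $|\nabla_A\chi|\leq\sqrt\sigma/\rho$ by \eqref{eq:density}. So \eqref{eq:chi3} will follow from the Cauchy--Schwarz inequality and the two bounds
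\begin{equation}\label{eq:two}
\int_{\{\rho>2t\}}\rho^{-2}\,dx\leq C\delta/t^2,\qquad\int_{\{\rho>2t\}}\sigma\,dx\leq C\delta.
\end{equation}
The first integral equals $\int_{2t}^\infty2a^{-3}(m(2t)-m(a))\,da$. By \eqref{eq:layers} this is at most $\delta/(2t^2)+c_0/t\leq C\delta/t^2$. For the second one, let $\phi:=(\rho-t)_+$. Identity \eqref{eq:identity} gives
\[
\int|\nabla\phi|^2\,dx+\frac12\int_{\{\rho>2t\}}\sigma\,dx\leq\int\phi^2\,dx+t\int\phi\,dx.
\]
The function $\phi$ vanishes outside a set of measure $m(t)\leq m(2s)\leq|B|+\delta$. Hence, by the Faber--Krahn inequality,
\[
\int|\nabla\phi|^2\,dx\geq\Big(1+\frac\delta{|B|}\Big)^{-2/d}\int\phi^2\,dx\geq\Big(1-\frac\delta{|B|}\Big)\int\phi^2\,dx.
\]
Since $\int\phi^2\,dx\leq\int\phi\,dx\leq m(t)\leq C$ and $t\leq\delta$, the second bound in \eqref{eq:two} follows.

\emph{Step 4. Conclusion.} We insert \eqref{eq:chi1}--\eqref{eq:chi3} into Proposition \ref{counting} with $\epsilon=\lambda^{-1/2}\leq t$. The result is
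\[
\frac{(2\pi)^d}{v_d\lambda^{d/2}}N(\lambda)\geq|B|-Ct+\frac78\,\delta-C\delta\Big(\frac{\log\lambda}{\lambda t^2}+\frac{\log\lambda}{\sqrt\lambda\,t}\Big).
\]
The expression in parentheses is at most $2/L$. We fix $L$ so large that the terms containing $\delta$ have a non-negative sum. This proves \eqref{eq:count}.

Since $N(\lambda_k)<k$, it follows that $K_dk\geq\lambda_k^{d/2}(1-\eta)$ with $\eta=C\lambda_k^{-1/2}\log(2\lambda_k)$. If $\eta>1/2$, then $\lambda_k\leq C$. Otherwise $\lambda_k\leq Ck^{2/d}$ and $(K_dk)^{2/d}\geq\lambda_k(1-\eta)$. In both cases we obtain \eqref{eq:single}. \qed

\subsection{Proof of Theorem \ref{ppw}}

Let $\alpha:=j_{d/2}/R$. Put $\gamma(r):=J_{d/2}(\alpha r)/J_{(d-2)/2}(r)$ for $r<R$ and $\gamma(r):=\gamma(R-)$ for $r\geq R$, and let $\Phi:=\gamma'^2+(d-1)\gamma^2/r^2$. It is shown in \cite{AB} that $\gamma$ is non-decreasing, that $\Phi$ is bounded and non-increasing, and that
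\begin{equation}\label{eq:ab}
\int_B\Phi z^2\,dx=(\alpha^2-1)\int_B\gamma^2z^2\,dx.
\end{equation}

Let $f(x):=\gamma(|x|)x/|x|$. The continuous vector field $y\mapsto\int f(x-y)\rho(x)^2\,dx$ points inwards on large spheres, so it has a zero. After a translation, every $f_l\,\omega$, $1\leq l\leq d$, is therefore orthogonal to $\omega$. Since $f_l$ is real, bounded and Lipschitz, we have $f_l\omega\in\Q$ and
\[
h[f_l\omega]=\re h[\omega,f_l^2\omega]+\int|\nabla f_l|^2\rho^2\,dx=\|f_l\omega\|^2+\int|\nabla f_l|^2\rho^2\,dx.
\]
Applying the variational principle and summing over $l$, we get
\begin{equation}\label{eq:gap}
(\lambda_2-1)\int\gamma^2\rho^2\,dx\leq\int\Phi\rho^2\,dx.
\end{equation}

Let $z_0:=z$ on $[0,R]$ and $z_0:=0$ beyond $R$, and normalize $\omega$ by $\int\rho^2\,dx=\int z_0^2\,dx$. By Proposition \ref{chiti} there is $r_0\in[0,R]$ such that $\rho^*\leq z_0$ for $r<r_0$ and $\rho^*\geq z_0$ for $r>r_0$. For every bounded non-increasing function $\Psi\geq0$ of $|x|$, rearrangement then gives
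\[
\int\Psi\,(\rho^2-z_0^2)\,dx\leq\int\big(\Psi-\Psi(r_0)\big)\big((\rho^*)^2-z_0^2\big)\,dx\leq0.
\]
Taking $\Psi=\Phi$ and $\Psi=\gamma(R)^2-\gamma^2$, we see that \eqref{eq:gap} remains true with $z_0$ in place of $\rho$. By \eqref{eq:ab} this means that $\lambda_2\leq\alpha^2$. \qed

\section{Sums of eigenvalues}\label{sec:sums}

Here we prove Proposition \ref{riesz}, following \cite{L,HPS}. Let $u_j$ be orthonormal eigenfunctions of $H$ and put $\chi_\xi:=e^{i\xi\cdot x}\chi\in\Q$. By the spectral theorem,
\begin{align*}
\sum_j(\lambda-\lambda_j)_+|(\chi_\xi,u_j)|^2&\geq\lambda\|\chi_\xi\|^2-h[\chi_\xi]\\
&=(\lambda-|\xi|^2)\|\chi\|^2-h[\chi]-2\xi\cdot\im\int\overline\chi\,\nabla_A\chi\,dx.
\end{align*}
We integrate over the ball $|\xi|^2<\lambda-h[\chi]/\|\chi\|^2$. The term linear in $\xi$ drops out, and the right side becomes
\[
\frac{2v_d}{d+2}\,\|\chi\|^2\Big(\lambda-\frac{h[\chi]}{\|\chi\|^2}\Big)_+^{1+d/2}.
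\]
On the left side we use $\int_{\R^d}|(\chi_\xi,u_j)|^2\,d\xi=(2\pi)^d\|\chi u_j\|^2\leq(2\pi)^d$. \qed

\section{Lower bound on the counting function}\label{sec:count}

To prove Proposition \ref{counting} we need a large subspace on which $h[u]<\lambda\|u\|^2$. We look for it among the functions $u=f\chi$ with $f$ band-limited. In a suitable inner product, the form $\lambda\|f\chi\|^2-h[f\chi]$ is close in trace norm to an operator whose spectrum we control, but which is not self-adjoint. The next lemma deals with this situation.

\subsection{A lemma on matrices}

\begin{lemma}\label{matrix}
Let $T$, $Y=Y^*$ and $W\geq0$ be operators in a finite-dimensional complex Hilbert space. Assume that all eigenvalues of $T$ lie in $[1/2,\infty)$ and that
\[
|\langle(T-Y)x,x\rangle|\leq\langle Wx,x\rangle\qquad\text{for all }x.
\]
Then the quadratic form of $Y$ is positive definite on a subspace of codimension at most $18\tr W$.
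\end{lemma}

The lemma rests on the classical weak-type estimate for triangular truncation, which goes back to Matsaev and Krein; see \cite{GK}. The proof below includes that estimate.

\begin{proof}
By Schur's theorem there is an orthonormal basis in which $T=T_0+S$, where $T_0\geq1/2$ is diagonal and $S$ is strictly upper triangular. For a Hermitian matrix $E$, let $Z(E)$ be the upper triangular matrix with entries $iE_{ll}$ on the diagonal and $2iE_{ln}$ for $l<n$. The map $Z$ is real-linear, $\im Z(E)=E$, and $Z(\im T)=S$.

We claim that if $E\geq0$ and $s>0$, then $Z=Z(E)$ satisfies
\begin{equation}\label{eq:weak}
\|Zx\|\leq s\|x\|\quad\text{on a subspace of codimension at most }2s^{-1}\tr E.
\end{equation}
Indeed, $Z+is$ is invertible, and by triangularity $X:=\re\big(Z(Z+is)^{-1}\big)$ has trace $\sum_lE_{ll}/(E_{ll}+s)\leq s^{-1}\tr E$. For $y=(Z+is)x$ we have
\[
\langle Xy,y\rangle=\|Zx\|^2+s\langle Ex,x\rangle,\qquad\|y\|^2=\|Zx\|^2+2s\langle Ex,x\rangle+s^2\|x\|^2.
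\]
Thus $X\geq0$, so $X$ has at most $2s^{-1}\tr E$ eigenvalues greater than $1/2$. Moreover, $\langle Xy,y\rangle\leq\frac12\|y\|^2$ is equivalent to $\|Zx\|\leq s\|x\|$. This proves \eqref{eq:weak}.

Now decompose $\im T=E_+-E_-$ into its positive and negative parts. Since $Y$ is Hermitian, $|\langle(\im T)x,x\rangle|\leq\langle Wx,x\rangle$. Summing over an eigenbasis of $\im T$ gives $\tr E_++\tr E_-\leq\tr W$. We apply \eqref{eq:weak} with $s=1/6$ to both terms of $S=Z(E_+)-Z(E_-)$. It follows that $\|Sx\|\leq\frac13\|x\|$ on a subspace of codimension at most $12\tr W$. Furthermore, $W<1/6$ on a subspace of codimension at most $6\tr W$. For $x\neq0$ in the intersection of these subspaces,
\[
\langle Yx,x\rangle\geq\re\langle Tx,x\rangle-\langle Wx,x\rangle>\Big(\frac12-\frac13-\frac16\Big)\|x\|^2=0.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{counting}}

We abbreviate
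\[
w:=|\chi|^2,\qquad\beta:=\overline\chi\,\nabla_A\chi,\qquad e:=|\nabla_A\chi|^2+V|\chi|^2.
\]
Since $|\chi|\in H^1(\R^d)$, we have $w\in W^{1,1}(\R^d)$, and $\nabla w=\beta+\overline\beta$. Let $\kappa:=\sqrt{(1-\epsilon)\lambda}$, and let $P$ be the orthogonal projection in $L_2(\R^d)$ onto the functions whose Fourier transform is supported in $\{|\xi|\leq\kappa\}$. It acts by convolution with
\[
p(y)=(2\pi)^{-d/2}(\kappa/|y|)^{d/2}J_{d/2}(\kappa|y|),
\]
and $p(0)=\int p^2\,dy=(2\pi)^{-d}v_d\kappa^d$. The operator $G:=PwP$ is trace class and satisfies $0\leq G\leq1$. Let $\mathcal M$ be the span of its eigenfunctions with eigenvalues in $[1/2,1]$.

\emph{Step 1. The dimension of $\mathcal M$.} As in Landau's work \cite{La}, we compare the traces of $G$ and $G^2$. We have $\tr G=p(0)\int w\,dx$ and $\tr G^2=\iint w(x)w(x+y)p(y)^2\,dx\,dy$. The polynomial $2g^2-g$ is at most $0$ on $[0,1/2]$ and at most $1$ on $[1/2,1]$. Hence
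\begin{align*}
\dim\mathcal M&\geq\tr(2G^2-G)\\
&=p(0)\int(2w^2-w)\,dx-\iint|w(x+y)-w(x)|^2p(y)^2\,dx\,dy.
\end{align*}
We have $p(y)^2\leq C\kappa^{2d}(1+\kappa|y|)^{-d-1}$ and, because $0\leq w\leq1$,
\[
\int|w(x+y)-w(x)|^2\,dx\leq2\min\big\{|y|\,\|\beta\|_1,\ \|\chi\|^2\big\}.
\]
We use the first entry of the minimum for $\kappa|y|\leq1/\epsilon$ and the second one otherwise. Since also $|2w^2-w|\leq w$ and $0\leq\lambda^{d/2}-\kappa^d\leq C\epsilon\lambda^{d/2}$, we obtain
\begin{equation}\label{eq:dim}
\frac{(2\pi)^d}{v_d\lambda^{d/2}}\dim\mathcal M\geq\int(2w^2-w)\,dx-C\epsilon\|\chi\|^2-C\,\frac{\|\beta\|_1}{\sqrt\lambda}\log\frac1\epsilon.
\end{equation}

\emph{Step 2. The form on $\mathcal M$.} Functions $f$ in the range of $P$ are bounded together with all their derivatives, so $f\chi\in\Q$. We equip $\mathcal M$ with the inner product
\[
\langle f,g\rangle:=\int f\,\overline{(\lambda+\Delta)g}\,dx=\int(\lambda-|\xi|^2)\hat f\,\overline{\hat g}\,d\xi,
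\]
which is positive definite because $\kappa^2<\lambda$. Let $T$ be the restriction of $G$ to $\mathcal M$. Its eigenvalues lie in $[1/2,1]$, regardless of the inner product. Define operators $Y$ and $W$ in $\mathcal M$, Hermitian with respect to $\langle\cdot,\cdot\rangle$, by
\begin{align*}
\langle Yf,f\rangle&:=\lambda\|f\chi\|^2-h[f\chi],\\
\langle Wf,f\rangle&:=\int\Big(e|f|^2+|\beta|\big(\lambda^{1/2}|f|^2+\lambda^{-1/2}|\nabla f|^2\big)\Big)dx.
\end{align*}
Put $\zeta:=f\,\nabla\overline f$. The product rule gives
\[
\langle Yf,f\rangle=\int\Big(w\big(\lambda|f|^2-|\nabla f|^2\big)-e|f|^2-\beta\cdot\zeta-\overline\beta\cdot\overline\zeta\Big)dx.
\]
Since $(\lambda+\Delta)f$ lies in the range of $P$, an integration by parts gives
\[
\langle Tf,f\rangle=\int wf\,\overline{(\lambda+\Delta)f}\,dx=\int\Big(w\big(\lambda|f|^2-|\nabla f|^2\big)-(\beta+\overline\beta)\cdot\zeta\Big)dx.
\]
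Therefore
\[
|\langle(T-Y)f,f\rangle|=\Big|\int\Big(e|f|^2+\overline\beta\cdot(\overline\zeta-\zeta)\Big)dx\Big|\leq\langle Wf,f\rangle.
\]
By Lemma \ref{matrix}, $h[f\chi]<\lambda\|f\chi\|^2$ for all $f\neq0$ in a subspace of $\mathcal M$ of codimension at most $18\tr W$. The strict inequality shows that $f\mapsto f\chi$ is injective on this subspace. So the variational principle yields
\begin{equation}\label{eq:minmax}
N(\lambda)\geq\dim\mathcal M-18\tr W.
\end{equation}

\emph{Step 3. The trace of $W$.} Let $(f_l)$ be a basis of $\mathcal M$ which is orthonormal for $\langle\cdot,\cdot\rangle$. By Fourier inversion and Bessel's inequality, $\sum_l|f_l(x)|^2\leq I$ and $\sum_l|\nabla f_l(x)|^2\leq\lambda I$ for every $x$, where
\[
I:=\frac1{(2\pi)^d}\int_{|\xi|\leq\kappa}\frac{d\xi}{\lambda-|\xi|^2}\leq\frac{dv_d}{2(2\pi)^d}\,\lambda^{d/2-1}\log\frac1\epsilon.
\]
Thus $\tr W\leq I\big(h[\chi]+2\sqrt\lambda\,\|\beta\|_1\big)$. Inserting this and \eqref{eq:dim} into \eqref{eq:minmax} finishes the proof. \qed

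\section{Properties of the ground state}\label{sec:ground}

\subsection{Proof of Proposition \ref{trunc}}

The function $g(t):=F(t)/t$ is constant near $0$, bounded and Lipschitz, and $tg'(t)$ is bounded. Every $u\in\Q$ lies in $W^{1,1}_{loc}(\Omega)$ and satisfies
\begin{equation}\label{eq:chain}
\begin{gathered}
|u|\,\nabla|u|=\re(\overline u\,\nabla_Au),\\
\nabla_A\big(g(|u|)u\big)=g(|u|)\nabla_Au+g'(|u|)\,u\,\nabla|u|.
\end{gathered}
\end{equation}
The corners of $F$ play no role here, since $\nabla|u|=0$ almost everywhere on each level set of $|u|$.

Let $\psi_n\in C_0^\infty(\Omega)$ converge to $\omega$ in $\Q$. The functions $g(|\psi_n|)\psi_n$ are Lipschitz with compact support in $\Omega$, so they belong to $\Q$. They are bounded in $\Q$ by \eqref{eq:chain}, and they converge to $\omega_F$ in $L_2$. Hence $\omega_F\in\Q$.

Now take $u=\omega$ in \eqref{eq:chain} and recall that $F'=g+tg'$. We find
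\begin{align*}
|\nabla_A\omega_F|^2&=F'(\rho)^2|\nabla\rho|^2+g(\rho)^2\big(|\nabla_A\omega|^2-|\nabla\rho|^2\big),\\
\re\big(\nabla_A\omega\cdot\overline{\nabla_A\omega_F}\big)&=F'(\rho)|\nabla\rho|^2+g(\rho)\big(|\nabla_A\omega|^2-|\nabla\rho|^2\big).
\end{align*}
The first formula gives \eqref{eq:density}. The second one, together with the eigenvalue equation $h[\omega,\omega_F]=(\omega,\omega_F)$, gives \eqref{eq:identity}. \qed

\subsection{Proof of Proposition \ref{chiti}}

Put $U(r):=\int_0^r\rho^*(a)a^{d-1}\,da$. We first show, by Talenti's argument \cite{T} (see also \cite{FLM}), that $\rho^*$ is locally Lipschitz on $(0,\infty)$ and that
\begin{equation}\label{eq:talenti}
-(\rho^*)'(r)\leq r^{1-d}U(r)\qquad\text{for a.e. }r>0.
\end{equation}
Identity \eqref{eq:identity} with $F(\rho)=\min\{(\rho-t)_+,\eta\}$ gives
\[
\int_{\{t<\rho\leq t+\eta\}}|\nabla\rho|^2\,dx\leq\eta\int_{\{\rho>t\}}\rho\,dx,\qquad t,\eta>0.
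\]
By the isoperimetric inequality, the coarea formula and the Cauchy--Schwarz inequality, it follows that
\[
\Big(\int_t^{t+\eta}dv_d^{1/d}m(a)^{1-1/d}\,da\Big)^2\leq\big(m(t)-m(t+\eta)\big)\,\eta\int_{\{\rho>t\}}\rho\,dx.
\]
We divide by $\eta^2$, let $\eta\to0$ and write $m(t)=v_d\,r(t)^d$. This yields $1\leq-r'(t)\,r(t)^{1-d}U(r(t))$ for almost every $t$ with $m(t)>0$. Let $0<r_1<r_2$. For $\rho^*(r_2)<t<\rho^*(r_1)$ the non-increasing function $r(t)$ takes values in $[r_1,r_2]$. Integrating over these $t$ we obtain
\[
0\leq\rho^*(r_1)-\rho^*(r_2)\leq\int_{r_1}^{r_2}r^{1-d}U(r)\,dr,
\]
which proves the Lipschitz continuity and \eqref{eq:talenti}.

The function $Z(r):=\int_0^rz(a)a^{d-1}\,da$ is positive on $(0,R)$, and $-z'=r^{1-d}Z$. Hence, almost everywhere on $(0,R)$,
\[
(\rho^*Z-zU)'=Z\big((\rho^*)'+r^{1-d}U\big)\geq0.
\]
Since $\rho^*Z\geq0$ and $U(r)\to0$ as $r\to0$, we conclude that $\rho^*Z-zU\geq0$ on $(0,R)$. Using \eqref{eq:talenti} once more, we arrive at
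\[
z^2\Big(\frac{\rho^*}z\Big)'=(\rho^*)'z-\rho^*z'\geq r^{1-d}(\rho^*Z-zU)\geq0.
\]
So $\rho^*/z$ is non-decreasing. The remaining assertions follow by letting $r\to0$. \qed

\end{document}
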